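# Sharp uniform-in-diffusivity mixing for steady two-dimensional flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Albritton–Beekie and Liss–Luan proved that a parallel shear flow of finite type mixes a passive scalar at its inviscid rate, uniformly in the diffusivity. We extend this to every steady Hamiltonian flow on a closed surface with nondegenerate stagnation points and a period function of finite type. The exponent is always optimal, and in some cases there is a logarithmic loss. For the cellular flow we obtain the rate $t^{-1}\log^K t$, uniformly in the diffusivity.

## 1. Setting and results

Let $M$ be a closed, connected, oriented Riemannian surface. Let $H$ be a smooth function on $M$, with values in $\mathbb R$ or in a circle, whose critical points (if any) are nondegenerate. Put
$$u=\nabla^\perp H,\qquad A=u\cdot\nabla,\qquad L=\nu\Delta-A,\qquad S(t)=e^{tL},\qquad 0\le\nu\le1 .$$

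A connected component of a level set of $H$ is a periodic orbit, a *centre*, or a *graph* of saddles and separatrices. On a periodic orbit, let $T$ be the period and $PF$ the time average of $F$. The operator $P$ is an orthogonal projection in $L^2$ and a contraction in every $L^p$. Put $Q=1-P$.

Locally $T$ is a smooth function of $H$, including at centres (see §2.1). The *order* of a periodic orbit or of a centre is the order of vanishing of $T'=dT/dH$ there.

**Standing assumption.** All orders are finite.

Let $N_o$ be the largest order of a periodic orbit, and $N_c$ the largest order of a centre ($N_c=0$ if there is none). Put $N=\max(N_o,N_c)$. In the real-analytic case the assumption fails only if $T$ is constant on an open family of orbits, and then the flow does not mix at $\nu=0$.

### Previous results

*Shear flows.* Coti Zelati [CZ] proved uniform-in-$\nu$ mixing for a class of monotone shears. Suppose $u=(b(y),0)$ on $\mathbb T^2$ and $b'$ vanishes to order at most $N$. Albritton and Beekie [AB] proved the uniform rate $\langle t\rangle^{-1/(N+1)}$ from $L^2_xH^1_y$ to $L^2_xH^{-1}_y$, with an additional enhanced dissipation factor. Liss and Luan [LL, Theorem 1.1] obtained this rate from $\ell^2_kW^{1,1}_y$ to $\ell^2_kW_y^{-1,\infty}$. They proposed general autonomous two-dimensional flows as a direction for further work.

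*Other steady flows.* For the cellular flow $H=\sin x_1\sin x_2$ and $\nu=0$, Bruè, Coti Zelati and Marconi [BCM, Theorem 3] place the $H^1\to H^{-1}$ rate between $t^{-1}$ and $t^{-1/3+\varepsilon}$. They place the enhanced dissipation time between $\nu^{-1/2}$ and $\nu^{-6/7-\varepsilon}$. Hu, Li and Zhang [HLZ] prove the rate $t^{-1}$ for $\nu=0$ and data supported away from equilibria, separatrices and zeros of $T'$. Dolce, Johansson and Sorella [DJS] prove enhanced dissipation for a class of flows with closed streamlines around one centre. I know of no earlier sharp uniform-in-$\nu$ mixing estimate for a steady flow with separatrices.

### New results

**Theorem 1.** Put $\mathcal C(t)=|\langle S(t)f,Qg\rangle|+|\langle S(t)Qf,g\rangle|$. There are $C,K$, depending only on $(M,H)$, such that (a)–(c) hold for all $\nu\in[0,1]$ and $t\ge0$.

(a) $\mathcal C(t)\le C\langle t\rangle^{-\frac1{N+1}}\log^K(2+t)\,\|f\|_{H^1}\|g\|_{H^1}$.

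(b) If $N_o>N_c$, then (a) holds without the logarithm.

(c) If $u$ has no zeros, then $N_o>N_c$, and
$$\mathcal C(t)\le C\langle t\rangle^{-\frac1{N+1}}\big(\|f\|_{L^\infty}+\|\nabla f\|_{L^1}\big)\big(\|g\|_{L^\infty}+\|\nabla g\|_{L^1}\big).$$

(d) The exponent is optimal for every $H$: for $\nu=0$ and large $t$, $\|QS(t)\|_{H^1\to H^{-1}}\ge C^{-1}t^{-1/(N+1)}$.

**Theorem 2.** There are $C,K,\nu_0>0$ such that, for $0<\nu\le\nu_0$ and $t\ge t_\nu:=\nu^{-\frac{N+1}{N+2}}\log^K(1/\nu)$,
$$t\,\|QS(t)\|_{L^2\to H^{-1}}+t^{1/2}\|QS(t)\|_{L^2\to L^2}\le C\log^K(1/\nu).$$

**Theorem 1(c) contains [LL, Theorem 1.1].** Adding a constant to $b$ multiplies each $x$-mode by a unimodular factor, so assume $b>0$. Then $H$ is circle-valued without critical points, and $T=2\pi/b$. Applying (c) to $e^{ix}F(y)$ and $e^{ix}G(y)$ gives, for $\mu\le1$,
$$|\langle e^{s(\mu\partial_y^2-ib)}F,G\rangle|\le Ce^{\mu s}\langle s\rangle^{-1/(N+1)}\|F\|_{W^{1,1}}\|G\|_{W^{1,1}}.$$
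The mode $k\ge1$ evolves by $e^{-\nu k^2t}$ times this operator, with $s=kt$ and $\mu=\nu/k$. Negative modes follow by conjugation, and one sums in $\ell^2_k$.

**The cellular flow.** Here $T=4\int_0^{\pi/2}(1-(1-H^2)\sin^2\vartheta)^{-1/2}d\vartheta$. Thus $T'\neq0$ for $0<|H|\le1$, and $N=0$. For every $f$ with $Pf=0$ we obtain
$$\sup_{0\le\nu\le1}\|S(t)f\|_{H^{-1}}\le C\langle t\rangle^{-1}\log^K(2+t)\|f\|_{H^1}.$$
Even at $\nu=0$ this closes the gap in [BCM], up to logarithms. Theorem 2 gives homogenisation along streamlines by time $\nu^{-1/2}\log^K(1/\nu)$.

I do not know whether the logarithms are necessary. No exponential factor as in [AB] is claimed, since in general $\Delta$ does not commute with $P$.

### Method

Where $T'\ne0$ there is a vector field $X$ with $[A,X]=A$. We commute $X$ with $S(t)$. The viscous error $\nu[\Delta,X]$ has order two, so it is controlled by the energy dissipation of one forward and one adjoint solution. Section 3 localises this argument, and Section 4 treats long times.

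The field $X$ is a conjugate operator in the sense of Mourre; such operators were used for monotone shears in [GNRS]. The choice of the scale $\delta$ in §3.3 follows [AB]. Lemma 6 uses a hypocoercive cross term [V]. Deducing dissipation from mixing goes back to [CKRZ].

## 2. Preliminaries

We write $\|\cdot\|$, $\|\cdot\|_U$ and $\|\cdot\|_p$ for the norms of $L^2(M)$, $L^2(U)$ and $L^p(M)$. Vector fields act as derivations, and *invariant* means constant along orbits. Implicit constants depend only on $(M,H)$. Given a parameter $\ell\ge4$, the notation $x\lessapprox y$ means $x\le C\ell^Ky$. The constants $C,K$ may change from line to line.

### 2.1 Geometry

Call centres and graphs *singular*, and periodic orbits of positive order *twistless*. For such a component $\Gamma$, put $h=|H-H(\Gamma)|$ and let $U_r$ be the component of $\{h<r\}$ containing $\Gamma$. For small $r$, the set $U_r\setminus\Gamma$ is a finite union of annuli, called *collars*. Each is foliated by periodic orbits parametrised by $h\in(0,r)$.

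The isochore Morse lemma [CV] gives smooth area-preserving coordinates near each critical point in which $H$ is a smooth function, with nonzero derivative, of $x_1^2+x_2^2$ or of $x_1x_2$. Hence $T$ is smooth up to $h=0$ at a centre. In a collar of a graph, adding the passage times gives
$$T=T_1(h)\log(1/h)+T_2(h),\qquad T_1,T_2\text{ smooth up to }0,\quad T_1(0)>0. \tag{1}$$
In particular there are finitely many twistless orbits. Fix $r_0$ small, so that the sets $U_{16r_0}$ of all singular and twistless components are disjoint.

Put $\kappa_r=r^{-1/2}$ at a centre and $\kappa_r=r^{-1}$ at a graph. Near a singular component,
$$T\lesssim\log\tfrac1h,\qquad |U_r|\lesssim r\log\tfrac1r,\qquad|\nabla H|^2\gtrsim h,\qquad |\nabla H|\lesssim r\kappa_r\ \text{ on }U_{8r}. \tag{2}$$
The Hölder and Trudinger inequalities give, for singular $\Gamma$ and $e^{-\ell}\le r\le8r_0$,
$$\|F\|_{U_r}\lessapprox r^{1/2}\|F\|_\ell,\qquad \|F\|_\ell\lesssim\sqrt\ell\,\|F\|_{H^1}. \tag{3}$$

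Fix an even $\varphi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. Let $\zeta_r=\varphi(h/r)$ on $U_{2r}$ and $\zeta_r=0$ elsewhere. The function $\chi_r=\zeta_{2r}-\zeta_r$ is supported in $W_r=U_{4r}\setminus U_r$. Call the numbers $2^{-j}r_0$ *dyadic*. For dyadic $\epsilon$, summing over dyadic $r$,
$$\zeta_{r_0}=\zeta_\epsilon+\sum_{\epsilon\le r<r_0}\chi_r. \tag{4}$$

### 2.2 Averaging

Put $n=\nabla H/|\nabla H|^2$ and $a=\operatorname{div}n$. Then $|\nabla^jn|\lesssim|\nabla H|^{-1-j}$, and $nF=F'$ for invariant $F$. We have
$$[A,n]=aA,\qquad (TPF)'=TP(nF+aF),\qquad T'=TPa. \tag{5}$$
For the first identity, apply the Lie derivative along $n$ to $\iota_u\mathrm{vol}=\pm dH$ and use $nH=1$. For the second, note that $TPF$ is the flux of $Fn$ through the orbit, and use the divergence theorem. The third is the case $F=1$.

Also $|\nabla F|^2=|\nabla H|^2|nF|^2+|\nabla H|^{-2}|AF|^2$. For singular $\Gamma$ this gives
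$$|\nabla F|\lesssim\kappa_r\big(r|nF|+|AF|\big)\quad\text{on }W_r. \tag{6}$$

Let $\Phi_s$ be the flow of $u$. On periodic orbits define
$$RF=\frac1T\int_0^T\Big(s-\frac T2\Big)F\circ\Phi_s\,ds .$$
Then $AR=RA=Q$ and $PR=0$. If $\bar a$ is the maximum of $|a|$ on the orbit, then
$$|RF|\le TP|F|,\qquad |nRF|\le5T\,P\big(|nF|+\bar a|F|\big). \tag{7}$$
The first bound is clear. For the second, put $w=RF$. By (5),
$$P(nw)=-P(aw),\qquad A(nw)=nQF+aQF,\qquad nPF=P(nF+aF)-(Pa)(PF).$$
Now write $nw=P(nw)+RA(nw)$ and use the first bound.

**Lemma 3.** Let $\|g\|_{H^1}\le1$. Then $\|Rg\|\lesssim1$, and $Rg$ is bounded in $H^1$ outside any fixed neighbourhood of the singular components. Let $\Gamma$ be singular and $e^{-\ell}\le r\le r_0$. Let $w=\zeta Rg$, where $\zeta$ is invariant and $|\zeta|+r|\zeta'|\lesssim1$ on $W_r$. Then
$$\|w\|_{W_r}+\|Aw\|_{W_r}+r\|nw\|_{W_r}\lessapprox r^{1/2},\qquad\|\nabla w\|_{W_r}\lessapprox r^{1/2}\kappa_r .$$

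*Proof.* The first claims follow from (7) and $\|Rg\|\le\|T\|_4\|g\|_4$. On $W_r$ we have $T\lessapprox1$, $\bar a\lesssim1/r$, $\|ng\|_{W_r}\lesssim r^{-1/2}$ and $\|g\|_{W_r}\lessapprox r^{1/2}$. Apply (7), the identity $Aw=\zeta Qg$, and (6). ∎

### 2.3 Parabolic estimates

For a smooth vector field $X$, put $B_X=\nabla X+\nabla X^{\mathsf T}$. Then
$$\nabla(XF)\cdot\nabla G+\nabla F\cdot\nabla(XG)=X(\nabla F\cdot\nabla G)+B_X(\nabla F,\nabla G). \tag{8}$$
Integration by parts gives
$$-\langle[\Delta,X]F,G\rangle=\int_M B_X(\nabla F,\nabla G)+G\,\nabla(\operatorname{div}X)\cdot\nabla F. \tag{9}$$

Let $\nu>0$. For smooth real $f,\psi$, put
$$f_s=S(s)f,\qquad\psi_s=S(s)^*\psi,\qquad v_s=A\psi_s,\qquad Z_s=(f_s,\psi_s,v_s).$$
Here $L^*=\nu\Delta+A$. By (9) with $X=u$,
$$\partial_sv_s=L^*v_s-\nu\operatorname{div}(B_u\nabla\psi_s). \tag{10}$$

**Lemma 4.**

(i) For Lipschitz invariant $\zeta$,
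$$\|\zeta Z_t\|^2+\nu\int_0^t\|\zeta\nabla Z_s\|^2ds\lesssim\|\zeta Z_0\|^2+\nu\int_0^t\big\||\nabla\zeta|Z_s\big\|^2ds .$$

(ii) For $4\le p<\infty$, $\|Z_t\|_p\lesssim\sqrt p\,\|Z_0\|_p$.

(iii) For $2\le p\le\infty$, $\|\nabla S(1)f\|_p\lesssim\nu^{-1/2}\|f\|_p$.

*Proof.* (i) Test each equation with $\zeta^2$ times its unknown. The transport terms vanish. Equation (10) produces an extra term $C\nu\|\zeta\nabla\psi_s\|^2$, which is absorbed by adding a large multiple of the inequality for $\psi_s$.

(ii) The norm $\|f_s\|_p$ is nonincreasing. Put $q=p/2$, $c=1+q\|B_u\|_\infty^2$ and $Y=v_s^2+c\psi_s^2$. Then
$$\begin{aligned}\frac1{q\nu}\frac d{ds}\int Y^q={}&-(q-1)\int Y^{q-2}\big(|\nabla Y|^2-2v_s\nabla Y\cdot B_u\nabla\psi_s\big)\\&-2\int Y^{q-1}\big(|\nabla v_s|^2+c|\nabla\psi_s|^2-\nabla v_s\cdot B_u\nabla\psi_s\big).\end{aligned}$$
By Young's inequality and $v_s^2\le Y$, this is at most $(q\|B_u\|_\infty^2-2c)\int Y^{q-1}|\nabla\psi_s|^2\le0$.

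(iii) This is Bernstein's argument. Bochner's formula gives $(\partial_s-L)|\nabla f_s|^2\le C_0|\nabla f_s|^2$. Hence $f_s^2+\nu se^{-C_0s}|\nabla f_s|^2$ is a subsolution, and $\nu|\nabla f_1|^2\le e^{C_0}S(1)(f^2)$. ∎

## 3. The commutator estimate

Let $0<\nu\le\nu_0$ and $t\ge t_0$, with $\nu_0$ small and $t_0$ large. Let $\eta$ be the smallest dyadic number with
$$\eta\ge\max\big(t^{-1/(N_c+1)},\ \nu^{1/(N_c+2)}\big).$$
In this section $\ell=\log(1/\eta)$.

**Proposition 5.** $\|QS(t)\|_{H^1\to H^{-1}}\lesssim t^{-1/(N_o+1)}+\eta\log^K(1/\eta)$.

### 3.1 Reduction and the main identity

Let $f,g$ be smooth and real, with $H^1$ norm at most $1$. Define $Z_s$ as in §2.3, with
$$\psi=(1-\zeta^\circ)Rg,\qquad \zeta^\circ=\sum_{\Gamma\text{ singular}}\zeta_\eta .$$
Then $\psi$ is smooth, $\int\psi=0$ and $\|Z_0\|\lesssim1$. By (3) and (7), $\|Z_0\|_\ell\lessapprox1$. For singular $\Gamma$, $\eta\le r\le8r_0$ and all $s\ge0$, Lemma 4 and (3) give
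$$\|Z_s\|_{U_r}+\sqrt\nu\,\|\nabla f_t\|_{U_r}\lessapprox r^{1/2}. \tag{11}$$

Since $A\psi=(1-\zeta^\circ)Qg$,
$$\langle f_t,Qg\rangle=\langle f_t,\zeta^\circ Qg\rangle+\nu\langle\nabla f_t,\nabla\psi\rangle+\langle f_t,L^*\psi\rangle. \tag{12}$$
The first term is $\lessapprox\eta$, by (3) and (11). In the second, each of the $O(\ell)$ singular sets $W_r$ with dyadic $r\ge\eta$ contributes $\lessapprox\sqrt\nu\,r\kappa_r\le\sqrt\nu$, by (11) and Lemma 3. The rest of $M$ contributes $O(\sqrt\nu)$ by Lemma 4(iii). So the second term is also $\lessapprox\eta$.

For invariant $\chi$, put
$$\mathcal I(\chi)=\int_0^t\langle\chi f_s,v_{t-s}\rangle\,ds .$$
The quantity $\langle f_s,L^*\psi_{t-s}\rangle$ does not depend on $s$. Integrating it and using the energy inequality gives
$$t\langle f_t,L^*\psi\rangle=\mathcal I(1)-\nu\int_0^t\langle\nabla f_s,\nabla\psi_{t-s}\rangle ds=\mathcal I(1)+O(1).$$
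It remains to prove
$$|\mathcal I(1)|\lesssim t^{N_o/(N_o+1)}+t\eta\,\ell^K. \tag{13}$$

Let $\chi$ be smooth and invariant, and vanish near all singular and twistless components. Define
$$X=\alpha n+\beta u,\qquad\alpha=\chi T/T',\qquad\beta=-\alpha Ra .$$
By (5), $A\beta=-\alpha Qa=\chi-\alpha a$. Therefore
$$[A,X]=\chi A,\qquad d:=\operatorname{div}X=\alpha'+\chi .$$
Note that $d$ is invariant and $\int d=0$. We have
$$\frac{\partial}{\partial s}\langle Xf_s,\psi_{t-s}\rangle=\big\langle(\chi A-\nu[\Delta,X])f_s,\psi_{t-s}\big\rangle .$$
Integrating in $s$ and using (9) gives the main identity:
$$\mathcal I(\chi)=\langle Xf,\psi_t\rangle+\langle f_t,(X+d)\psi\rangle+\nu\int_0^t\!\!\int_M\Big(B_X(\nabla f_s,\nabla\psi_{t-s})+\psi_{t-s}\nabla d\cdot\nabla f_s\Big)ds. \tag{14}$$

First take $\chi=1-\sum_\Gamma\zeta_{r_0}$, the sum running over all singular and twistless components. Then $X$ is a fixed smooth field, and $\|\psi_s\|\lesssim\|\nabla\psi_s\|$. So (14) and the energy inequality give $\mathcal I(\chi)=O(1)$. It remains to bound $\mathcal I(\zeta_{r_0})$ for each $\Gamma$.

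### 3.2 Singular components

Use (4) with $\epsilon=\eta$. By (11), $|\mathcal I(\zeta_\eta)|\lessapprox t\eta$.

Take $\chi=\chi_r$ with $\eta\le r<r_0$, and write $\kappa=\kappa_r$. Put $\gamma=r^{-N_c-1}$ at a centre and $\gamma=1$ at a graph. The definition of order and (1) give $|\alpha^{(j)}|\lessapprox\gamma r^{1-j}$ for $j\le2$. On $W_r$, (2) and (7) give
$$|\nabla n|+|a|\lesssim r^{-1},\quad|\nabla a|\lesssim r^{-3/2},\quad|na|\lesssim r^{-2},\quad|Ra|\lessapprox r^{-1},\quad|nRa|\lessapprox r^{-2}.$$
Using (6) and $A\beta=\chi-\alpha a$, we deduce
$$|\nabla(\alpha n)|+|d|+|\beta|+|A\beta|+r|n\beta|\lessapprox\gamma,$$
$$|\nabla d|+|\nabla\beta|+|\nabla A\beta|\lessapprox\gamma\kappa,\qquad|X|\lessapprox\gamma r\kappa .$$
By (11) and Lemma 3, the first two terms of (14) are $\lessapprox\gamma(r^{3/2}\kappa+r)$.

For the viscous term we drop the time indices. We have
$$B_X(\nabla f,\nabla\psi)=(B_{\alpha n}+\beta B_u)(\nabla f,\nabla\psi)+v\,\nabla\beta\cdot\nabla f+(Af)\,\nabla\beta\cdot\nabla\psi .$$
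In the last term we move $A$ off $f$. By (8),
$$\int(Af)\,\nabla\beta\cdot\nabla\psi=-\int f\big(\nabla A\beta\cdot\nabla\psi+\nabla\beta\cdot\nabla v-B_u(\nabla\beta,\nabla\psi)\big).$$
Hence the viscous term of (14) is
$$\lessapprox\gamma\nu\int_0^t\big(\|\nabla Z_s\|_{W_r}^2+\kappa^2\|Z_s\|_{W_r}^2\big)ds\lessapprox\gamma r(1+\nu t\kappa^2),$$
by Lemma 4(i) with $\zeta=\zeta_{4r}$ and by (11). For both centres and graphs we obtain
$$|\mathcal I(\chi_r)|\lessapprox r^{-N_c}+\nu t\,r^{-N_c-1}\le2t\eta .$$
There are $O(\ell)$ scales, so $|\mathcal I(\zeta_{r_0})|\lessapprox t\eta$.

### 3.3 Twistless orbits

Let $\Gamma$ have order $m\ge1$. Let $\delta$ be the smallest dyadic number with $\delta\ge\max(t^{-1/(m+1)},\nu^{1/(m+3)})$, and put $\varrho_r=r+\sqrt{\nu t}$. No logarithms are lost in this subsection.

Near $\Gamma$ we use action–angle coordinates $(I,\theta)$, with $\theta\in\mathbb R/\mathbb Z$ and $\Gamma=\{I=0\}$. The area element is $dI\,d\theta$, $P$ is the $\theta$-average, and $A=\omega(I)\partial_\theta$. Here $\omega=1/T$, and $d\omega/dI$ vanishes to exact order $m$ at $0$.

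**Lemma 6.** For $\delta\le r\le4r_0$,
$$\sup_{s\le t}\|Z_s\|_{U_r}^2+\nu\int_0^t\|\nabla Z_s\|_{U_r}^2ds+\frac\nu{r^2}\int_0^t\|QZ_s\|_{U_r}^2ds\lesssim\varrho_r .$$

*Proof.* Let $\tilde h=h$ on $U_{4r_0}$ and $\tilde h=4r_0$ elsewhere. Put $\zeta=\varrho_r/(\varrho_r+\tilde h)$. Then $\zeta\ge\frac12$ on $U_r$ and $|\nabla\zeta|\lesssim\zeta/\varrho_r$. By the trace theorem and (7), $P|Z_0|^2\lesssim1$ on $U_{4r_0}$. So $\|\zeta Z_0\|^2\lesssim\varrho_r+\min(\varrho_r^2,1)\lesssim\varrho_r$. Since $\nu t\le\varrho_r^2$, Lemma 4(i) and Gronwall's inequality bound the first two terms.

For the third term, let $z$ be a component of $Z$. It satisfies $\partial_sz\pm Az=\nu\operatorname{div}J$ with $|J|\lesssim|\nabla Z|$. Fix $c>0$ with $\{0<I<3cr\}\subset U_r$. Choose smooth probability densities $\phi_1,\phi_2$ supported in $(0,cr)$ and $(2cr,3cr)$ respectively, with $|\phi_j|+r|\partial_I\phi_j|\lesssim1/r$. Put
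$$q_j=\int\phi_jQz\,dI,\qquad\omega_j=\int\phi_j\omega\,dI,\qquad\sigma=r^{m+1},\qquad D(s)=r^{1/2}\|\nabla Z_s\|_{U_r}.$$
Then $|\omega_1-\omega_2|\gtrsim\sigma$, $|\omega-\omega_j|\lesssim\sigma$ on $U_r$, and $\nu r^{-2}\le\sigma$. Write $|\cdot|_\theta$ for the $L^2(d\theta)$ norm. By Cauchy–Schwarz in $I$, on $U_r$,
$$|Qz(I,\cdot)-q_j|_\theta\lesssim D,\qquad|q_1-q_2|_\theta\lesssim D. \tag{15}$$

Since $\int\phi_j(\omega-\omega_j)\,dI=0$, the equation gives $\partial_sq_j\pm\omega_j\partial_\theta q_j=\partial_\theta G_j$, where
$$G_j=\mp\int\phi_j(\omega-\omega_j)(Qz-q_j)\,dI+\nu\int\big(\phi_jJ^\theta-(\partial_I\phi_j)\,\partial_\theta^{-1}QJ^I\big)dI .$$
Thus $|G_j|_\theta\lesssim\sigma D$. Moreover,
$$\partial_s\langle q_1,\partial_\theta^{-1}q_2\rangle_\theta=\pm(\omega_1-\omega_2)\langle q_1,q_2\rangle_\theta-\langle G_1,q_2\rangle_\theta+\langle q_1,G_2\rangle_\theta .$$
Integrate in time and divide by $\omega_1-\omega_2$. Using (15), Young's inequality and $|q_j|_\theta^2\lesssim r^{-1}\|Z_s\|_{U_r}^2$, we get
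$$\int_0^t|q_1|_\theta^2\,ds\lesssim\int_0^tD^2ds+\frac{\varrho_r}{\sigma r}.$$
By (15) again, $\int_0^t\|Qz\|_{U_r}^2ds\lesssim r\int_0^tD^2ds+\varrho_r/\sigma\lesssim r^2\varrho_r/\nu$. ∎

Now use (4) with $\epsilon=\delta$. Since $Pv_s=0$, we have $\langle\zeta_\delta f_s,v_{t-s}\rangle=\langle\zeta_\delta Qf_s,Qv_{t-s}\rangle$. Lemma 6 and the choice of $\delta$ give
$$|\mathcal I(\zeta_\delta)|\lesssim\min(t,\delta^2/\nu)\,\varrho_\delta\lesssim\delta^{-m-1}\varrho_\delta .$$

Take $\chi=\chi_r$ with $\delta\le r<r_0$. Put $\gamma=r^{-m-1}$ and $U=U_{4r}$. Since $n-(Ra)u$ is a fixed smooth field near $\Gamma$,
$$|X|\lesssim\gamma r,\qquad|\nabla X|\lesssim\gamma,\qquad|\nabla d|\lesssim\gamma/r .$$
In (14), the terms $\langle Xf,\psi_t\rangle$ and $\langle f_t,X\psi\rangle$ are $O(\gamma r)$. By Lemma 6, $\langle f_t,d\psi\rangle$ and the $B_X$ term are $O(\gamma\varrho_r)$.

For the last term of (14), put $\phi=\zeta_r/\int\zeta_r$, $c(s)=\langle\psi_{t-s},\phi\rangle$ and $e(s)=\langle f_s,d\rangle$. The one-dimensional Poincaré inequality gives
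$$\|PF-\langle F,\phi\rangle\|_U\lesssim r\|\nabla F\|_U. \tag{16}$$
Hence $\|\psi_{t-s}-c(s)\|_U\lesssim\|Q\psi_{t-s}\|_U+r\|\nabla\psi_{t-s}\|_U$. By Lemma 6, replacing $\psi_{t-s}$ by $c(s)$ in that term costs $O(\gamma\varrho_r)$.

Since $d$ is invariant, $\dot e=-\nu\langle\nabla f_s,\nabla d\rangle$. What remains is therefore
$$-\int_0^tc\,\dot e\,ds=-[ce]_0^t+\int_0^t\dot c\,e\,ds .$$
We have $|ce|\lesssim\gamma\|\psi_{t-s}\|_U\|f_s\|_U$. Invariance of $\phi$ gives $|\dot c|\lesssim\nu r^{-3/2}\|\nabla\psi_{t-s}\|_U$. From $\int d=0$ and (16) we get $|e|\lesssim\gamma r^{3/2}\|\nabla f_s\|_U$. So this remainder is also $O(\gamma\varrho_r)$.

Thus $|\mathcal I(\chi_r)|\lesssim r^{-m-1}\varrho_r$. Summing over dyadic $r$, and using $\nu\le\delta^{m+3}$, $\delta\ge t^{-1/(m+1)}$ and $m\ge1$, we obtain
$$|\mathcal I(\zeta_{r_0})|\lesssim\delta^{-m}+\delta^{-m-1}\sqrt{\nu t}\le\delta^{-m}+\delta^{-(m-1)/2}t^{1/2}\le2t^{m/(m+1)} .$$
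This proves (13) and Proposition 5. ∎

## 4. Long times

In this section $\ell=\log(1/\nu)$, and $\nu_0$ is decreased as needed. We prove that $\|LS(t)\|_{L^2\to L^2}\lessapprox1/t$ for large $t$, and that $\|QF\|_{H^{-1}}\lessapprox\|LF\|$.

### 4.1 Two elementary bounds

Let $\Sigma$ be the union of the sets $U_{\nu^{10}}$ over all singular components. Then $|\Sigma|^{1/4}\lesssim\nu^2$, and $T\lessapprox1$ off $\Sigma$. For every invariant set $U$,
$$\|QF\|_U\lessapprox\|AF\|_U+\nu^2\|\nabla F\|. \tag{17}$$
Off $\Sigma$ this follows from $QF=RAF$ and (7). On $\Sigma$ it follows from Hölder's inequality and $\|QF\|_4\lesssim\|\nabla F\|$.

Next, let $\lambda\in\mathbb R$, and let $\zeta$ be invariant with $0\le\zeta\le1$ and $|\nabla\zeta|\lesssim\nu^{-1/2}$. Then
$$\|\zeta(A+i\lambda)F\|\lesssim\|(L-i\lambda)F\|+\sqrt\nu\,\|\nabla F\|_{\operatorname{supp}\zeta}. \tag{18}$$
To see this, pair $G=(L-i\lambda)F$ with $\nu\operatorname{div}(\zeta^2\nabla F)$ and take real parts. The $\lambda$ term vanishes, and by (8) the transport term is $O(\nu\|\zeta\nabla F\|^2)$. With $x=\nu\|\zeta\Delta F\|$ and $y=\sqrt\nu\|\nabla F\|_{\operatorname{supp}\zeta}$, we get $x^2\lesssim xy+y^2+\|G\|(x+y)$. Hence $x\lesssim y+\|G\|$, which gives (18).

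### 4.2 Decay of the time derivative

Put $\tau=\nu^{-(N+1)/(N+2)}$.

**Proposition 7.** There is $K$ such that $\|LS(t)\|_{L^2\to L^2}\lessapprox1/t$ for $t\ge\tau\ell^K$.

*Proof.* Let $F$ be smooth with $\|F\|=1$. Let $\lambda\in\mathbb R$ and $\mu=\|(L-i\lambda)F\|$. Then $\nu\|\nabla F\|^2\le\mu$ and $\|S(\tau)F-e^{i\lambda\tau}F\|\le\mu\tau$. Proposition 5 gives $\|QS(\tau)\|_{H^1\to H^{-1}}\lessapprox\nu^{1/(N+2)}=\nu\tau$. Hence
$$\|QF\|^2\le|\langle S(\tau)F,QF\rangle|+\mu\tau\lessapprox\nu\tau+\mu\tau .$$

Suppose $\mu\le\tau^{-1}\ell^{-K_1}$, with $K_1$ large. Then $\|PF\|\ge\frac12$. By (18), $\|(A+i\lambda)F\|\lesssim\sqrt\mu$. Applying $P$ gives $|\lambda|\lesssim\sqrt\mu$, so $\|AF\|\lesssim\sqrt\mu$. By (17), $\|QF\|\lessapprox\sqrt\mu$. The imaginary part of $\langle(L-i\lambda)F,F\rangle$ now gives
$$|\lambda|\le\mu+|\langle AF,QF\rangle|\lessapprox\mu .$$
So in all cases $\mu\ge\varepsilon\min(|\lambda|,\tau^{-1})$, where $\varepsilon=\ell^{-K_2}$ for some $K_2$. Since $L$ has compact resolvent,
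$$\|(L-i\lambda)^{-1}\|\le\varepsilon^{-1}\max(|\lambda|^{-1},\tau)\qquad(\lambda\ne0). \tag{19}$$

We may restrict to mean-zero functions. There $L$ generates an analytic semigroup and has spectrum in $\{\operatorname{Re}z<0\}$. Consider the contour $z=-\xi(\lambda)+i\lambda$, where
$$\xi(\lambda)=\tfrac\varepsilon2\min(|\lambda|,\tau^{-1})+(|\lambda|-\nu^{-2})_+ .$$
There is no spectrum on this contour or to its right:

- For $0<|\lambda|\le\nu^{-2}$, this follows from (19) and a Neumann series. On this part of the contour the resolvent has norm at most $1/\xi(\lambda)$.
- For $|\lambda|\ge\nu^{-2}$, note that the numerical range of $L$ lies in $\{x+iy:\ x\le-\nu y^2/\|u\|_\infty^2\}$. Points $x+i\lambda$ with $x\ge-|\lambda|$ are at distance at least $1$ from this set, so the resolvent there has norm at most $1$.

Therefore $LS(t)=\frac1{2\pi i}\int ze^{tz}(z-L)^{-1}dz$ along the contour. For $t\ge1$, splitting the integral at $|\lambda|=1/\tau$ gives
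$$\|LS(t)\|\lesssim\varepsilon^{-2}t^{-1}+\nu^{-4}\tau\varepsilon^{-1}e^{-\varepsilon t/(2\tau)} .$$
For $t\ge\tau\ell^2/\varepsilon$, the exponential is at most $4e^{-\ell^2/4}\tau/(\varepsilon t)$, so the last term is $O(1/t)$. ∎

### 4.3 A stationary estimate

**Proposition 8.** For smooth $F$, $\|QF\|_{H^{-1}}\lessapprox\|LF\|$.

*Proof.* We may assume that $F$ is real, $\int F=0$ and $\|LF\|=1$. The energy identity gives $\|F\|_{H^1}\lesssim1/\nu$.

Let $\Gamma$ be a graph, and put $E(r)=\|\nabla F\|_{U_r}^2$. For $\sqrt\nu\le r\le r_0$, (17) and (18) with $\zeta=\zeta_r$ give
$$\|QF\|_{U_r}\lessapprox q:=1+\sqrt{\nu E(2r)}. \tag{20}$$
The main point is that $\nabla F$ does not concentrate at $\Gamma$:
$$E(r)\lessapprox r\nu^{-2}\qquad(\sqrt\nu\le r\le2r_0). \tag{21}$$

*Step 1: $F$ is nearly constant on $U_r$.* For each separatrix $e$ of $\Gamma$, fix a flow box across $e$. It has coordinates $z=H-H(\Gamma)$ and flow time $s\in(0,s_0)$, and area element $dz\,ds$. Let $p_e(z)$ be the $s$-average of $F$ in the box. Then $|p_e|\lesssim1/\nu$ by the trace theorem, and
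$$|p_e(z)-p_e(0)|\lesssim\sqrt{rE(r)}\qquad(|z|<r).$$

Let $V\subset U_r$ be a collar bordering $e$. On $V$, the function $p_e-PF$ depends only on $z$ and equals the $s$-average of $QF$. So $\int|p_e-PF|^2dz\lessapprox q^2$, the integral running over the $z$-range of $V$. This has two consequences.

First, $\|F-p_e\|_V\lessapprox q$. Off $\Sigma$ this follows from (20) and $T\lessapprox1$. The contribution of $\Sigma$ is $\lesssim|\Sigma|^{1/4}/\nu\lesssim1$.

Second, if $e$ and $e'$ border a common collar, then
$$|p_e(0)-p_{e'}(0)|\le C\sqrt{rE(r)}+C\ell^Kr^{-1/2}q .$$
Consecutive separatrices at a saddle border a common collar, and $\Gamma$ is connected. So this bound holds for all $e,e'$.

Let $c=p_{e_0}(0)$ for one separatrix $e_0$, and let $\Lambda=C\sqrt{rE(r)}$ with $C$ large. Since $|U_r|\lessapprox r$, these bounds give
$$\big\|(|F-c|-\Lambda)_+\big\|_{U_r}\lessapprox q. \tag{22}$$

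*Step 2: proof of (21).* We use Stampacchia's truncations. Write $F-c=F_1+F_2$, where $F_1$ is the truncation of $F-c$ to $[-\Lambda,\Lambda]$. Test $LF$ with $F_1$ and with $\zeta_{r/2}^2F_2$. Both transport terms vanish, and we obtain
$$\nu\|\nabla F_1\|^2\lesssim\Lambda,\qquad\nu\|\nabla F_2\|_{U_{r/2}}^2\lesssim\nu r^{-2}\|F_2\|_{U_r}^2+\|F_2\|_{U_r}.$$
By (22) and Young's inequality, for some fixed $K\ge1$,
$$E(r/2)\lesssim\nu^{-1}\sqrt{rE(r)}+\ell^Kr^{-2}\big(1+\nu E(2r)\big)+r^2\nu^{-2}.$$

Put $\mathcal E(r)=\nu^2E(r)/r$ and $r_*=\sqrt\nu\,\ell^K$. For small $\nu$ and $r_*\le r\le r_0$, this yields
$$\mathcal E(r/2)\le C+C\sqrt{\mathcal E(r)}+\tfrac12\mathcal E(2r).$$
Also $\mathcal E\lesssim1$ on $[r_0/2,2r_0]$. So the supremum $\mathcal E_*$ of $\mathcal E$ over $[r_*/2,2r_0]$, which is finite, satisfies $\mathcal E_*\le C+C\sqrt{\mathcal E_*}+\mathcal E_*/2$. Hence $\mathcal E_*\lesssim1$. Since $E$ is nondecreasing, (21) follows.

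*Step 3: conclusion.* Let $g$ be smooth with $\|g\|_{H^1}\le1$. Decompose $\langle QF,g\rangle$ using (4) at each singular component. Take $\epsilon\in[\sqrt\nu,2\sqrt\nu)$ at graphs and $\epsilon\in[\nu,2\nu)$ at centres.

By (3), the innermost piece satisfies $|\langle QF,\zeta_\epsilon g\rangle|\lessapprox\epsilon^{1/2}\|QF\|_{U_{2\epsilon}}$. At a graph, $\|QF\|_{U_{2\epsilon}}\lessapprox\nu^{-1/4}$ by (20) and (21). At a centre, $\|QF\|\lessapprox\nu^{-1/2}$ by (17) and (18). In both cases the piece is $\lessapprox1$.

There remain $O(\ell)$ pieces, with $\chi=\chi_r$ or $\chi=1-\sum_{\Gamma\text{ singular}}\zeta_{r_0}$. For each, put $w=\chi Rg$. Then
$$\langle QF,\chi g\rangle=\langle F,Aw\rangle=\langle LF,w\rangle+\nu\langle\nabla F,\nabla w\rangle .$$
By Lemma 3 the first term is $O(1)$. At a graph, the second is $\lessapprox\nu\sqrt{E(4r)}\,r^{-1/2}\lessapprox1$, by Lemma 3 and (21). For all other pieces, $\|\nabla w\|\lessapprox1$ and $\nu\|\nabla F\|\lesssim1$. ∎

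## 5. Proofs of the theorems

**Proof of Theorem 2.** Let $F=S(t)f$ with $\|f\|=1$. Proposition 7 gives $\|LF\|\lessapprox1/t$, and Proposition 8 then gives $\|QF\|_{H^{-1}}\lessapprox1/t$. Also $\nu\|\nabla F\|^2\le\|LF\|$, so (17) and (18) give $\|QF\|\lessapprox t^{-1/2}$. ∎

**Proof of Theorem 1.** Replacing $H$ by $-H$ replaces $S(t)$ by its adjoint, so it suffices to bound $\langle S(t)f,Qg\rangle$. By approximation we may take $f,g$ smooth and real. The case $t\le t_0$ is trivial. The case $\nu\ge\nu_0$ follows from $\|S(t)f-\bar f\|\le e^{-c\nu t}\|f\|$, where $\bar f$ is the mean of $f$. The case $\nu=0$ follows by letting $\nu\to0$. So let $0<\nu\le\nu_0$ and $t\ge t_0$.

*Parts (a) and (b).* If $t\ge t_\nu$, then $\log(1/\nu)\le2\log t$, and Theorem 2 gives the bound $t^{-1}\log^Kt$. This suffices for (a). It also suffices for (b), where $N\ge1$.

If $t\le t_\nu$, then
$$\nu\lesssim t^{-\frac{N+2}{N+1}}\log^Kt .$$
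This is trivial when $\nu\le t^{-2}$, and otherwise it follows from $\log(1/\nu)\le2\log t$. Since $\log(1/\eta)\le\log t$, Proposition 5 gives the bound
$$t^{-\frac1{N_o+1}}+\Big(t^{-\frac1{N_c+1}}+t^{-\frac{N+2}{(N+1)(N_c+2)}}\Big)\log^Kt .$$
Both exponents in the bracket are at least $1/(N+1)$, and both are strictly larger if $N_c<N$. This proves (a) and (b).

*Part (c).* There are no singular components, and $T$ attains a maximum, so $N=N_o\ge1$. Repeat Section 3 with $f,g$ normalised in the norms of (c). Now $\psi=Rg$, and (7) gives $\|Z_0\|_\infty+\|\nabla\psi\|_1\lesssim1$. Section 3.2 is not needed. Apart from $\|Z_0\|\lesssim1$, the $H^1$ norms entered in only three places.

1. The bound $P|Z_0|^2\lesssim1$ in Lemma 6 is now immediate.
2. The terms $\langle Xf,\psi_t\rangle$ and $\langle f_t,X\psi\rangle$ in (14) are still $O(\|X\|_\infty)$, by the maximum principle for $\psi_t$ and $f_t$.
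3. For the second term of (12), Nash's argument [Na], which is unaffected by a divergence-free drift, gives $\|S(1/\nu)\|_{L^2\to L^\infty}\lesssim1$. With the maximum principle and $L^2$ decay, this gives $\|f_s-\bar f\|_\infty\lesssim e^{-c\nu s}$. Lemma 4(iii) then yields $\nu|\langle\nabla f_t,\nabla\psi\rangle|\lesssim\sqrt\nu\,e^{-c\nu t}\lesssim t^{-1/2}$.

Hence $|\mathcal I(1)|\lesssim t^{N/(N+1)}$, and (12) gives (c).

*Part (d).* Let $\nu=0$. In action–angle coordinates take $f=\phi(I)e^{2\pi i\theta}$ with $\phi$ a real bump function. Then $Qf=f$ and
$$\langle S(t)f,Qf\rangle=\int\phi(I)^2e^{-2\pi it\omega(I)}dI .$$

- If $N=0$, fix $\phi$ and test against $g=S(t)f$. Then $\|g\|_{H^1}\lesssim\langle t\rangle$, while $\langle S(t)f,Qg\rangle=\|f\|^2$.
- If a periodic orbit has order $N\ge1$, take $\phi$ supported near it and nonzero on it. By stationary phase [St, Ch. VIII, §1.3], the modulus of the integral is asymptotic to $ct^{-1/(N+1)}$ with $c>0$.
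- If a centre has order $N$, use the coordinates of [CV], with $I=\pi|x|^2$. Take $\phi(I)=\phi_0(I/\epsilon)$, where $0\ne\phi_0\in C_c^\infty(1,2)$ and $\epsilon=ct^{-1/(N+1)}$. Then $\|f\|_{H^1}\lesssim1$. For small $c$ the phase varies by less than $1$ on the support, so the integral has modulus $\gtrsim\epsilon$. ∎
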